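\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\RB}{\mathcal{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\step}[1]{\smallskip{\it #1}}

\title{The Steiner ratio for the mailing problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every metric space and for every exponent $\alpha\in(0,1)$, the
mailing problem admits a network which branches only at the given terminals and whose
energy is within an absolute constant of the optimum. We deduce a constant-factor
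approximation algorithm for multicommodity buy-at-bulk network design with power costs
in arbitrary graphs. We also show that the bound on the energy fails for general
concave costs.
\end{abstract}

\maketitle

\section{Introduction}

In a communication or transportation network, one line of large capacity is usually
cheaper than many small ones. Gilbert \cite{Gi} modelled this by letting the price of a
unit length of line be a concave function of the flow through it, the standard choice
being $\theta\mapsto\theta^\alpha$ with $0<\alpha<1$. When every unit of mass has a
prescribed origin and a prescribed destination, the search for the cheapest network is
called the \emph{mailing problem} in the theory of branched transportation \cite{BCM},
and \emph{uniform multicommodity buy-at-bulk network design} in computer science
\cite{AwAz}. The endpoint $\alpha=0$ is the Steiner forest problem, while for
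$\alpha=1$ every unit of mass follows a shortest path.

Optimal networks generally have junctions which are not terminals. The largest factor
that such junctions can save is the \emph{Steiner ratio}. For $\alpha=0$ it is at most
$2$ in every metric space, by an argument of Moore \cite{GP}. The ratio for
flow-dependent costs was studied in the plane by Trietsch and Handler \cite{TH} and by
Du and Hwang \cite{DH}. Random retractions onto the terminals give a bound which grows
with the dimension in $\mathbb R^n$ \cite{LN}, and the bound $O(\log k/\log\log k)$ for
$k$ terminals in a general metric space \cite{CKR,FHRT}. If origins and destinations are
not paired, the corresponding question concerns the canonical embeddings of
Lipschitz-free $p$-spaces, for which we refer to \cite{AlAn}.

The algorithmic theory has a similar gap. On a graph with $n$ vertices, tree embeddings
give an $O(\log n)$-approximation for every concave cost \cite{AwAz,FRT}. For arbitrary
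concave costs the factor $O(\log^{1/4-\varepsilon}n)$ is impossible, unless NP has
randomized quasi-polynomial algorithms \cite{An}. Constant factors are known if all the
mass has the same destination \cite{GMM}, and for the \emph{rent-or-buy} costs
$\min\{\theta,x\}$ \cite{KGR,GKPR}.

To our knowledge, for no $\alpha\in(0,1)$ was it known whether the Steiner ratio of the
mailing problem is bounded over all metric spaces, or whether the problem can be
approximated within a constant factor in general graphs. We answer both questions in the
affirmative. The statement needs a few definitions.

\smallskip
Let $(X,d)$ be a metric space. A \emph{coupling} is a finite list
$\pi=(s_i,t_i,m_i)_{i}$, where $s_i\ne t_i$ are points of $X$ and $m_i>0$. The points
$s_i,t_i$ are the \emph{terminals}, and $S$ denotes the set of terminals. A \emph{plan}
$\PP$ for $\pi$ assigns to each $i$ a path $\gamma_i$ from $s_i$ to $t_i$, that is, a
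finite sequence of distinct points of $X$. The \emph{load} of an unordered pair $e=uv$
is the sum $\theta_\PP(e)$ of the masses $m_i$ for which $u$ and $v$ are consecutive in
$\gamma_i$. Writing $d(e):=d(u,v)$, we set
\[
\E^\alpha(\PP):=\sum_e d(e)\,\theta_\PP(e)^\alpha,\qquad
\RB_x(\PP):=\sum_e d(e)\min\{\theta_\PP(e),x\}\quad(x>0).
\]
For $S\subset Y\subset X$, let $\E^\alpha(\pi,Y)$ be the infimum of $\E^\alpha$ over the
plans with vertices in $Y$. By concavity, it would not decrease if a mass could be split
among several paths. Finally, let $\rho(x)$ be the infimum of $\RB_x$ over all plans in
$X$, and put
\[
\I^\alpha(\pi):=\alpha(1-\alpha)\int_0^\infty x^{\alpha-2}\rho(x)\,dx .
\]
In this integral a different network may be used for each value of $x$. Our main result
says that one network, supported on the terminals, does almost as well.

\begin{theorem}\label{t:main}
There is an absolute constant $C$ such that, for every $\alpha\in(0,1)$, every metric
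space $X$ and every coupling $\pi$ with set of terminals $S$,
\[
\I^\alpha(\pi)\le \E^\alpha(\pi,X)\le \E^\alpha(\pi,S)\le C\,\I^\alpha(\pi).
\]
In particular $\E^\alpha(\pi,S)\le C\,\E^\alpha(\pi,X)$.
\end{theorem}

\begin{remark}
Some assumption on the cost is needed. Theorem~\ref{t:lower} shows that for the concave
cost $1+\theta$ the Steiner ratio of $k$ terminals can be as large as $c\sqrt{\log k}$.
Our constant is very large: the proof gives $C=10^{12}$. We do not determine the optimal
value, not even in the plane.
\end{remark}

The proof is constructive. In Theorem~\ref{t:alg} we turn it into a polynomial-time
algorithm for arbitrary graphs, whose approximation factor does not depend on $\alpha$.
The same theorem gives a constant factor for every concave cost $f$ which satisfies
$f(\Lambda\theta)\le\frac\Lambda2f(\theta)$ for some fixed $\Lambda$ and all $\theta$.

\section{Notation and preliminaries}

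We write $\#A$ for the cardinality of a set $A$.

\subsection{Graphs and forests}
All graphs are finite and have their vertices in $X$. An edge $e$ has length $d(e)$. We
denote by $\ell(G)$ the total length of a graph $G$, and by $d_G\ge d$ its shortest-path
distance. We say that $G$ \emph{joins} two points if they are equal or belong to the
same component of $G$. For a set $W$ of vertices, $\partial W$ is the set of edges with
exactly one endpoint in $W$.

\subsection{Costs}
A \emph{cost} is a concave nondecreasing function $f:[0,\infty)\to[0,\infty)$ which
vanishes only at $0$. A cost is subadditive, and $\sigma(\theta):=f(\theta)/\theta$ is
nonincreasing. We define $\E^f(\PP)$ and $\E^f(\pi,Y)$ as in the introduction, with
$f(\theta)$ in place of $\theta^\alpha$. The function
\[
\Psi(w,M):=w\,f(M/w),\qquad w,M>0,
\]
is $1$-homogeneous and nondecreasing in each variable. If a plan uses only the edges of
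a graph $H$, Jensen's inequality gives
\begin{equation}\label{e:jensen}
\E^f(\PP)\le\Psi(w,M)\qquad\text{whenever }\ \ell(H)\le w,\ \ \sum_i m_i\,\ell(\gamma_i)\le M .
\end{equation}

Throughout the paper $C_0:=4000$.

\begin{definition}
A cost $f$ is \emph{$(\Delta,B)$-regular}, where $\Delta\ge1$, if for every $\theta>0$
\begin{equation}\label{e:regular}
f(\Delta\theta)\le\frac{\Delta}{2C_0}f(\theta),\qquad \Delta f(\theta/\Delta)\le Bf(\theta).
\end{equation}
\end{definition}

The first inequality forces $\Delta\ge2C_0$. The cost $\theta^\alpha$ is
$(\Delta,3C_0)$-regular with $\Delta:=\lceil(2C_0)^{1/(1-\alpha)}\rceil$, because
$2C_0\le\Delta^{1-\alpha}\le2C_0+1$. A cost with
$f(\Lambda\theta)\le\frac\Lambda2f(\theta)$ for all $\theta$ is
$(\Lambda^{13},\Lambda^{13})$-regular, because $2^{13}\ge2C_0$.

\subsection{Concatenation}
We shall move mass through intermediate points and pay separately for each leg of the
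trip. For continuous traffic plans, the device of passing through the centre of a ball
while keeping the coupling is used in \cite{CDM}. We only need the following discrete
fact.

\begin{lemma}\label{l:conc}
Let $\pi$ be a coupling, and choose for each $i$ a chain of points $s_i=z_0,\dots,z_k=t_i$.
Distribute all the triples $(z_{l-1},z_l,m_i)$ with $z_{l-1}\ne z_l$ among couplings
$\pi_1,\dots,\pi_n$, and let $\PP_1,\dots,\PP_n$ be plans for them. Then $\pi$ has a plan
$\PP$, using only edges of these plans, with $\E^f(\PP)\le\sum_j\E^f(\PP_j)$.
\end{lemma}

\begin{proof}
Concatenate the paths along each chain and erase the loops. Then
$\theta_\PP\le\sum_j\theta_{\PP_j}$, and $f$ is nondecreasing and subadditive.
\end{proof}

\subsection{Known results}
We use three theorems from combinatorial optimization. In the first two, $G$ is a graph
with capacities $c(e)\ge0$, and the objects in the conclusion can be computed in
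polynomial time.

\begin{theorem}[see \cite{GH}]\label{t:GH}
There is a tree on the vertices of $G$ with the following property. Give each of its
edges the value $c(\partial W)$, where $W$ is one of the two sides of that edge and
$\partial W$ is taken in $G$. Then the least capacity of a cut of $G$ separating two
vertices equals the least value on the path between them in the tree.
\end{theorem}

\begin{theorem}[see \cite{AKR,GW}]\label{t:GW}
Let some disjoint sets of vertices be given. Assume that $c(\partial W)\ge1$ whenever
$W$ separates two vertices of one of these sets. Then $G$ contains a forest of length at
most $2\sum_e d(e)c(e)$ which joins any two vertices of the same set.
\end{theorem}

\begin{theorem}[see \cite{GKPR}]\label{t:RB}
There are an absolute constant $\kappa_0$ and a randomized polynomial-time algorithm
which, given a finite metric space, a coupling and $x>0$, returns a plan $\PP$ such that
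the expectation of $\RB_x(\PP)$ is at most $\kappa_0\rho(x)$.
\end{theorem}

\section{Light networks and an interpolation inequality}

In this section we estimate the energy by its two endpoint values: the length $w$ of a
forest joining all the pairs, and the linear cost $M=\sum_i m_id(s_i,t_i)$. By
\eqref{e:jensen}, it would be enough to find a graph of length $O(w)$ which preserves
distances up to a constant factor. Such a graph does not exist in general, as dense
graphs of large girth show. It does exist if each path may make one jump between two
points joined by a much shorter forest.

\begin{lemma}\label{l:light}
Let $F$ be a forest and $\Delta\ge1$. There are a graph $H$ and a forest $F'$, with
vertices among those of $F$, such that
\[
\ell(H)\le C_0\Delta\,\ell(F),\qquad \ell(F')\le \frac{C_0}{\Delta}\,\ell(F),
\]
and such that the following holds. Whenever $F$ joins $s$ and $t$, there are points
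$p,q$ joined by $F'$ with
\begin{equation}\label{e:stretch}
d_H(s,p)+d(p,q)+d_H(q,t)\le C_0\,d(s,t).
\end{equation}
\end{lemma}

The proof treats one length scale at a time, and keeps a tree which passes close to all
the points. A shortcut of this tree allows us to replace it by a shorter one at the next
scale, and the length saved pays for the new edges. Charging edges to a potential of
this kind is the method of Chechik and Wulff-Nilsen for light spanners \cite{CW}. The
distinction between sparse and dense points in Step~4 is also standard, see \cite{ACIM}.

\begin{proof}
We may treat the components of $F$ separately, and we may replace $F'$ at the end by a
spanning forest of it. So let $F=T_0$ be a tree of length $w>0$ with vertex set $Q$. Let
$a_0$ be the least distance between two points of $Q$, and put $a_j:=10^ja_0$. We start
with $H:=T_0$ and $F':=\emptyset$, and perform one stage for each $j\ge0$, up to the
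first $j$ with $a_j\ge\operatorname{diam}Q$. At the beginning of stage $j$ we have a tree
$T_j\subset H$ such that
\begin{enumerate}
\item every point of $Q$ is within $d_H$-distance $a_j$ of a vertex of $T_j$;
\item every edge of $T_j$ longer than $a_j/2$ is an edge of $T_0$.
\end{enumerate}
During stage $j$ we write $a:=a_j$. An edge is \emph{long} if its length exceeds $a/2$,
and $\lambda_j$ is the number of long edges of $T_j$.

\step{Step 1: pruning.}
Root $T_j$ at any vertex. Remove each non-root vertex $v$ such that $v$ and all its
descendants are within $d_{T_j}$-distance $a$ of the parent of $v$. The descendants of a
removed vertex are removed too, so what remains is a tree $T$. Every removed vertex is
within $d_{T_j}$-distance $a$ of a vertex of $T$. Put $g_j:=\ell(T_j)-\ell(T)$.

Let $v$ be a non-root vertex without children in $T$. Since $v$ was not removed, either
the edge to its parent is long, or the subtree removed below $v$ has length greater than
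$a/2$. Hence the number $L$ of these vertices is at most $\lambda_j+2g_j/a$. If $T$ has
an edge, it has at most $L+1$ vertices of degree one and at most $L-1$ of degree greater
than two. Therefore, in this case,
\begin{equation}\label{e:deg}
\#\{v\in T:\ \deg_Tv\ne2\}\le2\lambda_j+4g_j/a .
\end{equation}

\step{Step 2: centres.}
Let $U$ be the set of vertices $u$ of $T$ for which there is a vertex $u'$ of $T$ with
\begin{equation}\label{e:short}
d(u,u')\le5a,\qquad d_T(u,u')>16a .
\end{equation}
We fix one such $u'$ for each $u\in U$. If $T$ has no edge, then $U$ is empty. Choose a
maximal subset of $U$ whose points have mutual $d_T$-distances greater than $16a$. We
call its points \emph{centres}, and denote their number by $n_j$. For a centre $z$, let
$B_z$ be the set of vertices of $T$ within $d_T$-distance $8a$ of $z$. These sets are
pairwise disjoint.

A centre $z$ is \emph{clean} if every vertex of $B_z$ has degree two in $T$ and lies on
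no long edge of $T$. By \eqref{e:deg}, at most $4\lambda_j+4g_j/a$ centres are not
clean. If $z$ is clean, then $B_z$ is the vertex set of two paths issuing from $z$, each
longer than $8a-a/2$. We call them the \emph{arms} of $z$.

Declare two clean centres $y,z$ adjacent if $z'\in B_y$ or $y'\in B_z$. The point $z'$
is not in $B_z$, and it lies in at most one set $B_y$. So every subgraph of this
auxiliary graph has at most as many edges as vertices, and the graph is $3$-colourable.
Let $Z$ be a largest colour class. Then
\begin{equation}\label{e:Z}
z'\notin B_y\quad\text{for all }y,z\in Z,\qquad n_j\le4\lambda_j+4g_j/a+3\,\#Z .
\end{equation}

\step{Step 3: the next tree.}
Delete from $T$ the edges and the interior vertices of the $2\,\#Z$ arms of the points
of $Z$. This leaves a forest with $2\,\#Z+1$ components, in which every $z\in Z$ is
isolated. Add the edges $zz'$, $z\in Z$, to this forest and to $H$. By \eqref{e:Z}, the
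point $z'$ has not been deleted and is not in $Z$, so we get a forest with $\#Z+1$
components. Restoring all the arms would make it connected. Hence we can restore exactly
$\#Z$ of them and obtain a tree, which we call $T_{j+1}$.

We have exchanged $\#Z$ arms for $\#Z$ edges of length at most $5a$. Thus
\begin{equation}\label{e:gain}
b_j:=\ell(T)-\ell(T_{j+1})\ge\tfrac52\,a\,\#Z .
\end{equation}
In particular the new edges have total length at most $2b_j$. The deleted arms stay in
$H$, and each deleted vertex is within $d_T$-distance $8a$ of a point of $Z$. So (1)
holds for $T_{j+1}$, since $a+a+8a=a_{j+1}$. Property (2) holds because
$5a=a_{j+1}/2$.

The sum of all the numbers $g_j+b_j=\ell(T_j)-\ell(T_{j+1})$ is at most $w$. Moreover,
by (2),
\[
\sum_ja_j\lambda_j\le\sum_{e\in T_0}\ \sum_{j:\,a_j<2d(e)}a_j\le\frac{20}9\,w .
\]
Combining these facts with \eqref{e:Z} and \eqref{e:gain}, we find
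\begin{equation}\label{e:count}
\sum_ja_jn_j\le4\sum_ja_j\lambda_j+4\sum_j(g_j+b_j)\le13\,w .
\end{equation}

\step{Step 4: connecting the centres.}
From now on, distances between centres are measured with $d$. A centre is \emph{dense}
if at least $\Delta$ centres lie within distance $37a$ of it, and \emph{sparse}
otherwise. Choose a maximal set of dense centres with mutual distances greater than
$74a$, and call its points \emph{hubs}. The closed balls of radius $37a$ around the hubs
are disjoint, so there are at most $n_j/\Delta$ hubs.

We add to $H$ an edge from each sparse centre to every other centre within distance
$37a$. We also add an edge from each dense centre which is not a hub to one hub within
distance $74a$. The total length of these edges is at most $74\Delta an_j$. We add to
$F'$ a spanning forest of the graph in which two hubs are adjacent when their distance
is at most $185a$. Its length is at most $185an_j/\Delta$. This completes stage $j$.

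\step{Step 5: conclusion.}
By \eqref{e:count}, after the last stage
\[
\ell(H)\le w+2w+74\cdot13\,\Delta w\le C_0\Delta w,\qquad
\ell(F')\le185\cdot13\,w/\Delta\le C_0w/\Delta .
\]
Let $s\ne t$ be points of $Q$, and consider the stage for which $a/10<d(s,t)\le a$. By
(1) and Step~1, there are vertices $u,v$ of $T$ with $d_H(s,u)\le2a$ and
$d_H(t,v)\le2a$. In particular $d(u,v)\le5a$. If $d_T(u,v)\le16a$, then
$d_H(s,t)\le20a$, and we take $p=q=s$.

Otherwise $u,v\in U$. So there are centres $y,z$ with $d_T(u,y)\le16a$ and
$d_T(v,z)\le16a$, and they satisfy $d(y,z)\le37a$. If $y=z$, or if one of the two is
sparse, then $d_H(s,t)\le(4+32+37)a$, and again we take $p=q=s$. If both are dense, let
$p$ and $q$ be hubs with $d_H(y,p)\le74a$ and $d_H(z,q)\le74a$. Then $d(p,q)\le185a$, so
$F'$ joins $p$ and $q$. The left-hand side of \eqref{e:stretch} is at most
\[
(4+32+74+185+74)\,a=369\,a\le C_0\,d(s,t).\qedhere
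\]
\end{proof}

The factor in \eqref{e:stretch} does not depend on $\Delta$. This is what allows us to
iterate the lemma on the jumps.

\begin{proposition}[Interpolation inequality]\label{p:interp}
Let $f$ be a $(\Delta,B)$-regular cost and let $\pi$ be a coupling. Let $F$ be a forest
which joins $s_i$ and $t_i$ for every $i$, and assume that
\[
\ell(F)\le w,\qquad\sum_im_id(s_i,t_i)\le M .
\]
Then $\pi$ has a plan $\PP$, with vertices among those of $F$, such that
\[
\E^f(\PP)\le2BC_0\,\Psi(w,M).
\]
For $f(\theta)=\theta^\alpha$ this reads $\E^\alpha(\PP)\le6C_0^2\,w^{1-\alpha}M^\alpha$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{l:light}, and let $p_i,q_i$ be the points given by \eqref{e:stretch}
for the pair $s_i,t_i$. Send the mass $m_i$ from $s_i$ to $p_i$, and from $q_i$ to
$t_i$, along shortest paths of $H$. By \eqref{e:jensen} and \eqref{e:regular}, the
resulting plan has energy at most
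\[
\Psi(C_0\Delta w,C_0M)=C_0\Delta w\,f\Big(\frac M{\Delta w}\Big)\le BC_0\,\Psi(w,M).
\]
It remains to serve the coupling formed by the triples $(p_i,q_i,m_i)$ with
$p_i\ne q_i$. It satisfies the hypotheses of the proposition with the forest $F'$ and
with $w':=C_0w/\Delta\le w/2$, $M':=C_0M$. By \eqref{e:regular},
\[
\Psi(w',M')=\frac{C_0w}\Delta\,f\Big(\frac{\Delta M}w\Big)\le\frac12\,\Psi(w,M).
\]
We repeat the construction. After finitely many repetitions the forest is shorter than
the least distance between two vertices of $F$, so no triple is left. We conclude by
Lemma~\ref{l:conc}, summing the geometric series.
\end{proof}

\section{The Steiner ratio for the mailing problem}

We obtain Theorem~\ref{t:main} from a more precise statement, which will also be used in
Section~\ref{s:alg}. It assembles finitely many rent-or-buy plans, unrelated to each
other, into a single plan. For one destination, rent-or-buy costs were used as building
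blocks for concave costs by Goel and Estrin \cite{GE}.

\begin{theorem}\label{t:precise}
Let $f$ be a $(\Delta,B)$-regular cost and let $\pi$ be a coupling with set of terminals
$S$. There are levels $0<x_0<\dots<x_J$, depending only on $f$ and on the masses $m_i$,
such that
\begin{equation}\label{e:levels}
\sum_{j=0}^J\sigma(x_j)\min\{\theta,x_j\}\le5f(\theta)\qquad\text{for every }\theta\ge0,
\end{equation}
and such that the following holds. Given $\kappa\ge1$ and plans $\PP_0,\dots,\PP_{J-1}$
for $\pi$ with $\RB_{x_j}(\PP_j)\le\kappa\rho(x_j)$, one can construct a plan $\PP$ for
$\pi$, with vertices in $S$, such that
\begin{equation}\label{e:precise}
\E^f(\PP)\le512\,\kappa BC_0\sum_{j=0}^J\sigma(x_j)\rho(x_j).
\end{equation}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For every $\theta\ge0$ we have
\begin{equation}\label{e:mellin}
\alpha(1-\alpha)\int_0^\infty x^{\alpha-2}\min\{\theta,x\}\,dx=\theta^\alpha .
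\end{equation}
Hence $\I^\alpha(\pi)\le\E^\alpha(\PP)$ for every plan $\PP$, which is the first
inequality. The second one is obvious.

The function $\rho$ is positive, nondecreasing and concave, being an infimum of
functions with the last two properties and at least $d(s_i,t_i)\min\{m_i,x\}$ for each
$i$. It is linear for $x\le\min_im_i$ and constant for $x\ge\sum_im_i$. Therefore
$\rho(x)=\int\min\{\theta,x\}\,d\nu(\theta)$, where $\nu:=-\rho''$ is a finite positive
measure on $(0,\infty)$. By \eqref{e:mellin}, $\I^\alpha(\pi)=\int\theta^\alpha\,d\nu$.
Integrating \eqref{e:levels} with respect to $\nu$, for $f(\theta)=\theta^\alpha$, we get
\[
\sum_j\sigma(x_j)\rho(x_j)\le5\,\I^\alpha(\pi).
\]
Theorem~\ref{t:precise}, with $\kappa=2$ and $B=3C_0$, gives the third inequality with
$C=15360\,C_0^2<10^{12}$.
\end{proof}

In a rent-or-buy plan, a path may alternate many times between heavily and lightly
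loaded edges. The next lemma shows that one visit to a short forest is enough, and that
this forest can be built on the terminals.

\begin{lemma}\label{l:onehop}
Let $\PP$ be a plan for $\pi$, let $x>0$ and put $V:=\RB_x(\PP)$. There are a forest $F$
with vertices in $S$ and, for each $i$, points $p_i,q_i\in S$ joined by $F$, such that
\[
\ell(F)\le8V/x,\qquad\sum_im_i\big(d(s_i,p_i)+d(q_i,t_i)\big)\le4V .
\]
If $x\le\min_im_i$, then $p_i=s_i$ and $q_i=t_i$ for every $i$.
\end{lemma}

\begin{proof}
Let $G$ be the graph of the edges used by $\PP$. Write $\theta:=\theta_\PP$, and give
$G$ the capacities $c(e):=\min\{1,\theta(e)/x\}$, so that $\sum_ed(e)c(e)=V/x$. An edge
is \emph{heavy} if $\theta(e)\ge x$.

\step{Step 1: classes.}
Root the tree of Theorem~\ref{t:GH}, and delete its edges of value less than $1$. We
call \emph{classes} the vertex sets of the remaining components. Two vertices are in the
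same class exactly when every cut separating them has capacity at least $1$. In
particular the endpoints of a heavy edge are in the same class. By
Theorem~\ref{t:GW}, there is a forest $F^\circ\subset G$, with $\ell(F^\circ)\le2V/x$,
which joins any two vertices of the same class.

For a class $K$, let $W_K$ consist of the highest vertex of $K$ and of all its
descendants in the rooted tree. Then $c(\partial W_K)<1$; for the class of the root,
$\partial W_K$ is empty. So $\partial W_K$ contains no heavy edge, and
\begin{equation}\label{e:cut}
\sum_{e\in\partial W_K}\theta(e)<x .
\end{equation}

\step{Step 2: one visit per path.}
We say that $K$ is the \emph{top class} of $i$ if $\gamma_i$ meets $K$ and is contained
in $W_K$. There is at most one such class: if there were two, the highest vertex of each
would be a descendant of the highest vertex of the other. If $i$ has a top class, let
$\bar p_i$ and $\bar q_i$ be the first and the last vertex of $\gamma_i$ in it.
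Otherwise put $\bar p_i=\bar q_i:=s_i$. In both cases $F^\circ$ joins $\bar p_i$ and
$\bar q_i$. Let $\gamma_i'$ be the set of edges of $\gamma_i$ which come before
$\bar p_i$ or after $\bar q_i$.

Let $e$ be a heavy edge, with endpoints in the class $K$. If $e\in\gamma_i'$, then
$\gamma_i$ meets $K$, and $K$ is not the top class of $i$. So $\gamma_i$ uses an edge of
$\partial W_K$. By \eqref{e:cut}, the total mass of these indices $i$ is less than $x$.
It follows that for every edge $e$, heavy or not, the total mass of the indices with
$e\in\gamma_i'$ is at most $\min\{\theta(e),x\}$. Hence
\begin{equation}\label{e:disp}
\sum_im_i\big(d(s_i,\bar p_i)+d(\bar q_i,t_i)\big)\le\sum_im_i\,\ell(\gamma_i')\le V .
\end{equation}

\step{Step 3: moving to the terminals.}
Put $h(v):=\operatorname{dist}(v,S)$. Let $T$ be a component of $F^\circ$, where the
vertices of $G$ not covered by $F^\circ$ count as components. Scan the vertices of $T$
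in order of nondecreasing $h$, and select $v$ if its distance from all the previously
selected vertices of $T$ exceeds $2h(v)$. For every vertex $v$ of $T$ there is then a
selected vertex $\hat v$ with $d(v,\hat v)\le2h(v)$ and $h(\hat v)\le h(v)$. Fix a
nearest terminal for each selected vertex, and let $\tau(v)$ be the one fixed for
$\hat v$. Then
\begin{equation}\label{e:tau}
d(v,\tau(v))\le3h(v).
\end{equation}

We claim that the image of $\tau$ on $T$ is spanned by a tree of length at most
$4\ell(T)$, with no other vertices. This is trivial if only one vertex is selected.
Otherwise, regard the edges of $T$ as segments. Two selected vertices $v,v'$ satisfy
$d_T(v,v')>2\max\{h(v),h(v')\}$. So the balls of $T$ of radius $h(v)$ around the selected
vertices are disjoint, and each has length at least $h(v)$. Attaching every selected
vertex to its terminal therefore gives a connected graph of length at most $2\ell(T)$.
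The claim follows by traversing a spanning tree of this graph twice and skipping the
vertices which are not in the image of $\tau$.

Let $F$ be a spanning forest of the union of these trees, and put
$p_i:=\tau(\bar p_i)$, $q_i:=\tau(\bar q_i)$. Then $\ell(F)\le8V/x$, and $F$ joins $p_i$
and $q_i$. Since $h(\bar p_i)\le d(s_i,\bar p_i)$, \eqref{e:tau} gives
$d(s_i,p_i)\le4d(s_i,\bar p_i)$, and likewise $d(q_i,t_i)\le4d(\bar q_i,t_i)$. The
required estimate follows from \eqref{e:disp}.

Finally, if $x\le\min_im_i$, all the edges of $G$ are heavy. Each $\gamma_i$ then lies
in one class, so $\bar p_i=s_i$ and $\bar q_i=t_i$. These points are fixed by $\tau$, by
\eqref{e:tau}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:precise}]
In Step~1 we choose the levels, in the way cable types are selected in \cite{GMM}.
Lemma~\ref{l:onehop} then gives, for each pair $s_i,t_i$, one approximating pair at each
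level. In Step~2 we let the mass move from one approximation to the next, as long as the
error is small compared with $d(s_i,t_i)$. This telescoping is the same as in the
fundamental lemma of real interpolation \cite[Section 3.3]{BL}. In Step~3 we check that
the moves made at one level are joined by a short forest, and in Step~4 we apply
Proposition~\ref{p:interp} to each level.

\step{Step 1: choice of the levels.}
Put $x_0:=\min_im_i$. Let $\bar x$ be the first of the numbers $2x_0,4x_0,\dots$ which
is at least $\sum_im_i$. Given $x_j<\bar x$, let $x_{j+1}$ be the first
$y\in\{2x_j,4x_j,\dots\}$ such that either $y=\bar x$, or
\begin{equation}\label{e:double}
f(y)\ge2f(x_j)\quad\text{and}\quad\sigma(y)\le\tfrac12\sigma(x_j).
\end{equation}
The process stops at $x_J=\bar x$. Condition \eqref{e:double} fails for $y=x_{j+1}/2$,
and $f(y)\le f(2y)\le2f(y)$ for all $y$. Hence
\begin{equation}\label{e:alt}
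f(x_{j+1})\le4f(x_j)\qquad\text{or}\qquad\sigma(x_j)\le4\sigma(x_{j+1}).
\end{equation}

Let us check \eqref{e:levels} for $\theta>0$. Each term is at most $f(\theta)$. The
terms with $j<J$ and $x_j\le\theta$ equal $f(x_j)$, and they at least double with $j$.
The terms with $j<J$ and $x_j>\theta$ equal $\theta\sigma(x_j)$, and they at least halve
with $j$. So each of these two groups contributes at most $2f(\theta)$, and the term
$j=J$ contributes at most $f(\theta)$.

\step{Step 2: decomposition of the coupling.}
Write $d_i:=d(s_i,t_i)$ and $\rho_j:=\rho(x_j)$. Since $\rho(x)$ is nondecreasing and
$\rho(x)/x$ is nonincreasing,
\begin{equation}\label{e:mono}
\rho_j\le\rho_{j+1}\le\frac{x_{j+1}}{x_j}\,\rho_j .
\end{equation}
For $j<J$, apply Lemma~\ref{l:onehop} to $\PP_j$ and $x_j$. We obtain a forest $F_j$ and
points $p_i^j,q_i^j$, with $p_i^0=s_i$ and $q_i^0=t_i$. For $j=J$ we put
$F_J:=\emptyset$ and $p_i^J=q_i^J:=s_i$. Set
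$\delta_i^j:=d(s_i,p_i^j)+d(q_i^j,t_i)$. Then
\begin{equation}\label{e:data}
\ell(F_j)\le8\kappa\rho_j/x_j,\qquad\sum_im_i\delta_i^j\le4\kappa\rho_j
\qquad(0\le j\le J).
\end{equation}
For $j=J$ this holds because no load exceeds $x_J$, so that
$\rho_J=\sum_im_id_i=\sum_im_i\delta_i^J$.

Let $j(i)$ be the largest $j$ such that $\delta_i^k\le d_i/4$ for all $k\le j$. Since
$\delta_i^0=0$ and $\delta_i^J=d_i$, we have $0\le j(i)<J$. We send the mass $m_i$ along
the chain
\begin{equation}\label{e:chain}
s_i=p_i^0,\ p_i^1,\ \dots,\ p_i^{j(i)},\ q_i^{j(i)},\ \dots,\ q_i^1,\ q_i^0=t_i .
\end{equation}
For $0\le j<J$, let $\pi_j$ be the coupling formed by the following triples, omitting
those with equal endpoints:
\begin{itemize}
\item $(p_i^j,p_i^{j+1},m_i)$ and $(q_i^{j+1},q_i^j,m_i)$, for each $i$ with $j(i)>j$;
\item $(p_i^j,q_i^j,m_i)$, for each $i$ with $j(i)=j$.
\end{itemize}
In the first case the two distances add up to at most $\delta_i^j+\delta_i^{j+1}$. In
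the second case $d_i<4\delta_i^{j+1}$, so
$d(p_i^j,q_i^j)\le\delta_i^j+4\delta_i^{j+1}$. By \eqref{e:mono} and \eqref{e:data}, the
linear cost of $\pi_j$ is at most
\begin{equation}\label{e:M}
4\kappa\rho_j+16\kappa\rho_{j+1}\le20\kappa\rho_{j+1}.
\end{equation}

\step{Step 3: a forest for each level.}
The graph $G_j:=F_j\cup F_{j+1}$ joins the pairs of the second kind. Let $j(i)>j$. For
$k=j,j+1$, the points $p_i^k$ and $q_i^k$ lie in one component of $G_j$, whose length is
at least $d(p_i^k,q_i^k)\ge3d_i/4$. If the two components are different, we call the
edge $p_i^jp_i^{j+1}$ a \emph{link} between them. Its length is at most $d_i/2$, hence
less than the length of either component.

Consider the multigraph whose nodes are the components of $G_j$ and whose edges are the
links. Choose a spanning forest of it, root each of its trees, and charge each chosen
link to its endpoint farther from the root. Every component is charged at most once, so
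the chosen links have total length at most $\ell(G_j)$. Together with $G_j$, they join
all the pairs of $\pi_j$. By \eqref{e:mono} and \eqref{e:data}, these pairs are
therefore joined by a forest with vertices in $S$ and length at most
\begin{equation}\label{e:w}
2\ell(F_j)+2\ell(F_{j+1})\le32\kappa\rho_j/x_j .
\end{equation}

\step{Step 4: conclusion.}
By \eqref{e:M}, \eqref{e:w} and Proposition~\ref{p:interp}, the coupling $\pi_j$ has a
plan with vertices in $S$ and energy at most
$64\kappa BC_0\,\Psi(\rho_j/x_j,\rho_{j+1})$. The monotonicity of $\Psi$ and
\eqref{e:mono} give the two bounds
\[
\Psi(\rho_j/x_j,\rho_{j+1})\le\frac{\rho_j}{x_j}\,f(x_{j+1}),\qquad
\Psi(\rho_j/x_j,\rho_{j+1})\le\rho_{j+1}\,\sigma(x_j).
\]
Using one or the other according to \eqref{e:alt}, we get
\[
\Psi(\rho_j/x_j,\rho_{j+1})\le4\big(\sigma(x_j)\rho_j+\sigma(x_{j+1})\rho_{j+1}\big).
\]
We sum over $j$ and apply Lemma~\ref{l:conc} to the chains \eqref{e:chain}. This proves
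\eqref{e:precise}.
\end{proof}

\section{Approximation algorithms and general concave costs}\label{s:alg}

An instance of \emph{buy-at-bulk network design} with cost $f$ consists of a connected
undirected graph with positive rational edge lengths, and of a coupling with rational
masses whose terminals are vertices of the graph. One has to choose a path in the graph
for each pair, so as to minimize the sum over the edges of the length times $f$ of the
load.

\begin{theorem}\label{t:alg}
There is an absolute constant $C'$ such that, for every fixed $\alpha\in(0,1)$,
buy-at-bulk network design with cost $\theta^\alpha$ has a randomized polynomial-time
$C'$-approximation algorithm.

More generally, let $f$ be a cost which can be evaluated in polynomial time, and assume
that $f(\Lambda\theta)\le\frac\Lambda2f(\theta)$ for some fixed $\Lambda$ and all
$\theta>0$. Then the same conclusion holds, with a factor depending only on $\Lambda$.
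The Steiner ratio of $f$ is also bounded in terms of $\Lambda$, in every metric space.
\end{theorem}

Here the algorithm always returns a feasible solution, and attains the stated factor
with probability at least $1/2$. This probability can be amplified by repetition.

\begin{proof}
Let $X$ be the vertex set, with the shortest-path distance. Every solution in the graph
defines a plan in $X$ whose energy is no larger. Conversely, we can replace each edge of
a plan by a fixed shortest path and erase the loops; by subadditivity the energy does
not increase. So it is enough to approximate $\E^f(\pi,X)$.

In both cases $f$ is $(\Delta,B)$-regular, with $B=3C_0$ and $B=\Lambda^{13}$
respectively. For each level $x_j$ of Theorem~\ref{t:precise}, we run the algorithm of
Theorem~\ref{t:RB} $J+1$ times and keep the best plan. By Markov's inequality, with
probability at least $1-J2^{-J-1}\ge1/2$ the hypothesis of Theorem~\ref{t:precise} holds
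with $\kappa=2\kappa_0$. For every plan $\mathbf Q$, \eqref{e:levels} gives
\[
\sum_j\sigma(x_j)\rho(x_j)\le\sum_j\sigma(x_j)\RB_{x_j}(\mathbf Q)\le5\,\E^f(\mathbf Q).
\]
Hence the plan of Theorem~\ref{t:precise} has energy at most
$2560\,\kappa BC_0\,\E^f(\pi,X)$. Its vertices are terminals, so the same inequality,
with $\kappa=2$ and $X$ arbitrary, bounds the Steiner ratio.

All the remaining steps are deterministic. The number of levels is
$O(1+\log(\sum_im_i/\min_im_i))$. The number of stages in Lemma~\ref{l:light} and the
number of repetitions in Proposition~\ref{p:interp} are $O(\log(\#S\cdot A))$, where $A$
is the ratio of the largest to the smallest distance between two terminals. The number
of triples does not increase in these repetitions. Apart from Theorems~\ref{t:GH} and
\ref{t:GW}, each step only requires shortest paths, spanning forests and greedy
selections. So the running time is polynomial in the size of the input.
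\end{proof}

We finish by showing that the Steiner ratio is unbounded when the cost is allowed to be
almost linear for large loads. The example follows the pattern of the lower bound for
the $0$-extension problem in \cite{CKR}, with girth in place of expansion.

\begin{theorem}\label{t:lower}
Let $f(0)=0$ and $f(\theta)=1+\theta$ for $\theta>0$. For every integer $h\ge2$ there
are a finite metric space $X$ and a coupling $\pi$, with $\#S\le2^{(h+1)^2}$, such that
\[
\E^f(\pi,S)\ge\frac h9\,\E^f(\pi,X).
\]
\end{theorem}

\begin{proof}
Put $g:=h^2+2h$. By a theorem of Erd\H os and Sachs \cite{ES}, there is a connected
$3$-regular graph $G$ with $n\le2^{g+1}$ vertices and no cycle shorter than $g$. Let $X$
be its vertex set, with the graph distance. Choose a maximal set $S_0\subset X$ with
mutual distances at least $h$, and a breadth-first spanning forest with roots in $S_0$.
Every vertex $v$ is joined to its root $r(v)$ by at most $h-1$ edges of the forest.

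Let $A$ be the set of edges of $G$ outside the forest, so that
$\#A=3n/2-(n-\#S_0)>n/2$. For $e=uv\in A$ we have $r(u)\ne r(v)$, since $2h-1<g$. Let
$\gamma_e$ be the path from $r(u)$ to $r(v)$ which consists of $e$ and of edges of the
forest. We take $\pi:=(r(u),r(v),1/h)_{uv\in A}$, so that $S\subset S_0$. The paths
$\gamma_e$ are shorter than $2h$, and therefore
\[
\E^f(\pi,X)\le\frac{3n}2+\frac{3n}2\cdot\frac{2h}h=\frac{9n}2 .
\]

Now let $\PP$ be a plan with vertices in $S$, and let $N$ be the number of edges that it
uses. For each of them fix a shortest path in $G$, and record the edges of $A$ on this
path as a vector in $(\mathbb Z/2)^A$. Suppose that the path assigned by $\PP$ to the
index $e\in A$ is shorter than $h^2$. Together with $\gamma_e$, it gives a closed walk
in $G$ shorter than $g$. Such a walk uses every edge an even number of times, because
otherwise $G$ would contain a cycle shorter than $g$. Hence the unit vector of $e$ lies
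in the span of the $N$ recorded vectors.

It follows that at most $N$ paths of $\PP$ are shorter than $h^2$. Every edge of $\PP$
has length at least $h$, so
\[
\E^f(\PP)\ge hN+\frac1h\,h^2\max\{\#A-N,0\}\ge h\,\#A>\frac{hn}2 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{AKR} A.~Agrawal, P.~Klein and R.~Ravi, \emph{When trees collide: an
approximation algorithm for the generalized Steiner problem on networks}, SIAM J.
Comput. 24 (1995).

\bibitem{ACIM} D.~Aingworth, C.~Chekuri, P.~Indyk and R.~Motwani, \emph{Fast estimation
of diameter and shortest paths (without matrix multiplication)}, SIAM J. Comput. 28
(1999).

\bibitem{AlAn} F.~Albiac and J.~L.~Ansorena, \emph{Lipschitz extensions into $p$-Banach
spaces, and canonical embeddings of Lipschitz-free $p$-spaces for $0<p<1$},
arXiv:2603.28193.

\bibitem{An} M.~Andrews, \emph{Hardness of buy-at-bulk network design}, Proc. FOCS 2004.

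\bibitem{AwAz} B.~Awerbuch and Y.~Azar, \emph{Buy-at-bulk network design}, Proc. FOCS
1997.

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation spaces. An introduction},
Springer, 1976.

\bibitem{BCM} M.~Bernot, V.~Caselles and J.-M.~Morel, \emph{Optimal transportation
networks. Models and theory}, Lecture Notes in Math. 1955, Springer, 2009.

\bibitem{CKR} G.~C\u alinescu, H.~Karloff and Y.~Rabani, \emph{Approximation algorithms
for the $0$-extension problem}, SIAM J. Comput. 34 (2005).

\bibitem{CW} S.~Chechik and C.~Wulff-Nilsen, \emph{Near-optimal light spanners}, ACM
Trans. Algorithms 14 (2018).

\bibitem{CDM} M.~Colombo, A.~De~Rosa and A.~Marchese, \emph{Stability for the mailing
problem}, J. Math. Pures Appl. 128 (2019).

\bibitem{DH} D.~Z.~Du and F.~K.~Hwang, \emph{On a conjecture of Trietsch and Handler on
the flow-dependent Steiner ratio}, Networks 16 (1986).

\bibitem{ES} P.~Erd\H os and H.~Sachs, \emph{Regul\"are Graphen gegebener Taillenweite
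mit minimaler Knotenzahl}, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur.
Reihe 12 (1963).

\bibitem{FHRT} J.~Fakcharoenphol, C.~Harrelson, S.~Rao and K.~Talwar, \emph{An improved
approximation algorithm for the $0$-extension problem}, Proc. SODA 2003.

\bibitem{FRT} J.~Fakcharoenphol, S.~Rao and K.~Talwar, \emph{A tight bound on
approximating arbitrary metrics by tree metrics}, J. Comput. System Sci. 69 (2004).

\bibitem{Gi} E.~N.~Gilbert, \emph{Minimum cost communication networks}, Bell System
Tech. J. 46 (1967).

\bibitem{GP} E.~N.~Gilbert and H.~O.~Pollak, \emph{Steiner minimal trees}, SIAM J. Appl.
Math. 16 (1968).

\bibitem{GE} A.~Goel and D.~Estrin, \emph{Simultaneous optimization for concave costs:
single sink aggregation or single source buy-at-bulk}, Algorithmica 43 (2005).

\bibitem{GW} M.~X.~Goemans and D.~P.~Williamson, \emph{A general approximation technique
for constrained forest problems}, SIAM J. Comput. 24 (1995).

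\bibitem{GH} R.~E.~Gomory and T.~C.~Hu, \emph{Multi-terminal network flows}, J. Soc.
Indust. Appl. Math. 9 (1961).

\bibitem{GMM} S.~Guha, A.~Meyerson and K.~Munagala, \emph{A constant factor
approximation for the single sink edge installation problem}, SIAM J. Comput. 38 (2009).

\bibitem{GKPR} A.~Gupta, A.~Kumar, M.~P\'al and T.~Roughgarden, \emph{Approximation via
cost sharing: simpler and better approximation algorithms for network design}, J. ACM 54
(2007).

\bibitem{KGR} A.~Kumar, A.~Gupta and T.~Roughgarden, \emph{A constant-factor
approximation algorithm for the multicommodity rent-or-buy problem}, Proc. FOCS 2002.

\bibitem{LN} J.~R.~Lee and A.~Naor, \emph{Extending Lipschitz functions via random
metric partitions}, Invent. Math. 160 (2005).

\bibitem{TH} D.~Trietsch and G.~Y.~Handler, \emph{The Gilbert and Pollak conjecture: a
generalization}, Networks 15 (1985).

\end{thebibliography}

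\end{document}
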